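\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref,cleveref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,sibling=theorem]{definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\pad}{\operatorname{pad}}
\newcommand{\ctrl}{\operatorname{ctrl}}
\newcommand{\Enc}{\operatorname{Enc}}

\begin{document}

\title{A Tight Pass--Space Tradeoff for Approximate Minimum $(s,t)$-Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the space needed to compute a $(1+\epsilon)$-approximate minimum $(s,t)$-cut of a capacitated undirected graph in any constant number of streaming passes. With $p$ passes, the answer is $\min\{n^2,\,n/\epsilon^{1+1/(2^p-1)}\}$ bits, up to factors polylogarithmic in $n$ and subpolynomial in $1/\epsilon$. In particular, two passes reduce the $\tilde O(n/\epsilon^2)$ space of cut sparsifiers to $\tilde O(n/\epsilon^{4/3})$, and $O(\log\log(1/\epsilon))$ passes reduce it to $\tilde O(n/\epsilon)$. The lower bound holds even for estimating the max-flow value.

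Our algorithm guesses the direction of a max-flow on each arriving edge, counts the guessed flow exactly, and samples only the \emph{residual} capacity. Our lower bound nests $p$ layers of bounded-storage encryption in a graph whose approximate min-cuts decrypt all of them.
\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in a few sequential passes, without the memory to store them all. The standard way to approximate an $(s,t)$-min-cut in this model is to build a cut sparsifier~\cite{BK96}, which takes one pass and $\tilde O(n/\epsilon^2)$ space~\cite{AG09,AGM12}.\footnote{The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$.} Ahn and Guha~\cite{AG09}, who introduced sparsification to the streaming model, asked how the space must depend on $\epsilon$.

This question has been answered for two neighboring problems. Preserving \emph{all} cuts requires $\Omega(n/\epsilon^2)$ bits~\cite{ACKQWZ16}. For the \emph{global} min-cut, Ding~et~al.~\cite{DGL25} showed that the one-pass complexity is only $\tilde\Theta(n/\epsilon)$, and Liu~et~al.~\cite{LNSW26} recently extended this to streams with deletions. Both algorithms evaluate the polynomially many near-minimum global cuts one at a time. This approach is unavailable for $(s,t)$-cuts, since exponentially many of them can be minimum.

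Work on multiple passes has concentrated on exact $(s,t)$-min-cut. Simple unweighted graphs admit two-pass algorithms in $\tilde O(n^{5/3})$ space~\cite{RSW18}, now improved to $\tilde O(n^{3/2})$~\cite{KK26}. With capacities, van den Brand, Song and Weng~\cite{BSW26} obtain $\tilde O(n^{3/2})$ space in $\tilde O(\sqrt n)$ passes, while a constant number of passes requires $\Omega(n^2)$ space~\cite{ACK19}. There are also multi-pass lower bounds for directed reachability and matching~\cite{AR20,CKP21,AS23}. They transfer to undirected cuts, but the standard reduction needs $\epsilon=O(1/D)$ on graphs of average degree $D$, so it yields nothing beyond about $n/\epsilon$. To our knowledge, no constant-pass algorithm for capacitated graphs has improved on the exponent $2$ of $1/\epsilon$, and no multi-pass lower bound has exceeded the exponent $1$.

We show that neither exponent is correct for any constant $p\ge2$. The exponent for $p$ passes is
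\[ \gamma_p=\frac1{1-2^{-p}}=1+\frac1{2^p-1}, \]
which takes the values $2,\frac43,\frac87,\frac{16}{15},\ldots$

\begin{theorem}\label{thm:upper}
For every $p\ge1$ and $0<\epsilon\le1/2$, there is a randomized polynomial-time algorithm that makes $p$ passes over an undirected graph with polynomially bounded integer capacities, uses $\tilde O(n/\epsilon^{\gamma_p})$ bits, and with high probability\footnote{That is, with failure probability at most $n^{-K}$ for any desired constant $K$.} outputs a $(1+\epsilon)$-approximate $(s,t)$-min-cut and a $(1\pm\epsilon)$-estimate of the min-cut value.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that the following holds for all sufficiently large $n$, all $p\ge1$, and all $1/n\le\epsilon\le1/2$. A randomized $p$-pass algorithm that produces either of the two outputs in \Cref{thm:upper} with probability at least $2/3$, on graphs with integer capacities at most $n^3$, must use at least
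\[ \frac{\min\{n^2,\ n/\epsilon^{\gamma_p}\}}{\big(2^{\sqrt{\log(1/\epsilon)}}\log n\big)^{Cp}}\quad\text{bits.} \]
\end{theorem}

For example, let $\epsilon=n^{-c}$ for a constant $0<c<1$. Then $\Theta(\log\log n)$ passes are necessary and sufficient to reach the $\tilde O(n/\epsilon)$ space that global min-cut attains in a single pass.

The algorithm refines an implicit flow from pass to pass, and a better flow leaves less residual capacity to be estimated by sampling. Sampling a residual graph with probabilities from the undirected graph is due to Karger and Levine~\cite{KL15}. The fair cut algorithm of Li and Li~\cite{LL24} likewise shrinks the residual capacity of a cut while charging errors to the undirected graph. Exact signed-degree counters appear in~\cite{LNSW26}, and flows that are evaluated only when an edge arrives appear in~\cite{BSW26}. Our main task is to extend a flow on a sample to the unsampled edges in a way that is good for every cut at once. We insert the arriving edge into several independent samples, compute a max-flow in each, and let them vote on its direction. The analysis uses the leave-one-out symmetry familiar from learning theory~\cite{HLW94}.

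The lower bound follows the recursive plan of~\cite{AR20,CKP21,AS23}: to hide something from $p$ passes, hide the way to retrieve it from $p-1$ passes. In our setting, the hidden information must also have a large effect on the cut value. We build a gadget that reads from a table using control vertices held in place with capacity about $\beta$, and holds its output vertices in place with capacity about $\sqrt\beta$. This square root per level matches the square root that the algorithm gains per pass.

\subsection{Preliminaries}

The input is an undirected graph $G=(V,E)$ without parallel edges. The set $V$ and the terminals $s,t$ are known in advance. In each pass, every edge $e$ arrives once with its capacity $c_G(e)$, and there are no deletions. The output is determined by the final memory state. Our algorithm allows a different order in each pass, and our lower bound uses the same order in all passes. Logarithms are base $2$, and $[N]=\{1,\ldots,N\}$.

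An \emph{$(s,t)$-cut} is a set $S\subseteq V$ with $s\in S$ and $t\notin S$. We write $\partial S$ for the edges crossing $S$, and $\vec\partial S$ for the same edges as ordered pairs $(u,v)$ with $u\in S$. A function applied to a set denotes the sum over that set. The minimum of $c_G(\partial S)$ over $(s,t)$-cuts is $\lambda$, and the \emph{excess} of $S$ is $\ex(S)=c_G(\partial S)-\lambda$.

A \emph{flow} $f$ assigns to each edge $uv$ values $f(u,v)=-f(v,u)\in[-1,1]$, giving the fraction of its capacity used in each direction. Conservation is not required. If $H$ is $G$ or a reweighted subgraph of $G$, the \emph{demand} of $f$ at $v$ and the \emph{residual capacity} of $S$ are
\[ d_{H,f}(v)=\sum_{u}c_H(uv)f(v,u),\qquad R_{H,f}(S)=\sum_{(u,v)\in\vec\partial S}c_H(uv)\big(1-f(u,v)\big), \]
where absent edges have capacity zero. Edges inside $S$ cancel in $d_{H,f}(S)$, so
\begin{equation}\label{eq:split}
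c_H(\partial S)=d_{H,f}(S)+R_{H,f}(S).
\end{equation}

Given probabilities $q_e\in(0,1]$, a \emph{sample} $H$ contains each edge $e$ independently with probability $q_e$, at capacity $c_G(e)/q_e$. We write $H+e$ for $H$ with $e$ added at this capacity, unless it is already present.

\section{Streaming Min-Cut Algorithm}

This section proves \Cref{thm:upper}. We may assume that $\epsilon\ge1/n$, since otherwise we can store $G$. We may assume that $\lambda\ge1$, since a spanning forest built in the first pass handles $\lambda=0$. Finally, we may assume that $p=O(\log\log n)$, because $\epsilon^{-\gamma_p}\le2/\epsilon$ once $2^p-1\ge\log(1/\epsilon)$.

The algorithm relies on a sampling primitive whose error decreases with the residual capacity. Its proof is in \Cref{sec:sampling}.

\begin{restatable}{theorem}{Sampling}\label{thm:sampling}
For any $1\le D\le n^{O(1)}$, a polynomial-time one-pass algorithm can, with high probability, choose probabilities $q_e$ and draw polylogarithmically many independent samples in $\tilde O(nD)$ space, where the probabilities have the following properties.
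\begin{enumerate}
\item Each $1/q_e$ is a polynomially bounded integer that can be computed from $e$, $c_G(e)$ and the memory.
\item For every fixed flow $f$ and $\theta\in(0,1]$, with high probability a sample $H$ satisfies
\[ |R_{H,f}(S)-R_{G,f}(S)|\le\theta R_{G,f}(S)+\frac{c_G(\partial S)}{\theta D}\qquad\text{for all }S\subseteq V. \]
\end{enumerate}
\end{restatable}

If we can evaluate a flow $f$ on each arriving edge, then $n$ counters give us $d_{G,f}$ exactly. In view of~\eqref{eq:split}, we estimate $c_G(\partial S)$ by
\[ \Phi_{H,f}(S)=d_{G,f}(S)+R_{H,f}(S). \]
This estimate can be minimized with one max-flow.

\begin{lemma}\label{lem:solve}
Given $H$, the vector $d_{G,f}$, and the values of $f$ on $H$, one max-flow computation on $O(n+|E(H)|)$ arcs finds an $(s,t)$-cut minimizing $\Phi_{H,f}$, the minimum value $\hat\lambda$, and a flow $g$ on $H$ such that $R_{H,g}(S)\le\Phi_{H,f}(S)-\hat\lambda$ for every $(s,t)$-cut $S$.
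\end{lemma}
\begin{proof}
Let $b=d_{G,f}-d_{H,f}$, so that $\Phi_{H,f}(S)=c_H(\partial S)+b(S)$ by~\eqref{eq:split}. For each $v\ne s,t$, add to $H$ an arc $(v,t)$ of capacity $b(v)$ if $b(v)>0$, and an arc $(s,v)$ of capacity $-b(v)$ otherwise. The value of an $(s,t)$-cut $S$ in this network differs from $\Phi_{H,f}(S)$ by a constant independent of $S$. By max-flow/min-cut duality, a max-flow leaves residual capacity exactly $\Phi_{H,f}(S)-\hat\lambda$ across $S$. Let $g$ be its restriction to $H$, divided by the capacities. The edges of $H$ contribute $R_{H,g}(S)$ to this residual capacity, and the added arcs contribute a nonnegative amount.
\end{proof}

We run a deterministic max-flow algorithm on the sorted edge list, so that for fixed $G$ and $f$, the flow $g$ depends only on the edge set of $H$. Denote it by $g_{H,f}$. The full algorithm is as follows, with $D=128(2/\epsilon)^{\gamma_p}$, $T=\Theta(\log n)$, and $\sign(0)=0$.

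\begin{enumerate}
\item In pass $1$, use \Cref{thm:sampling} to draw samples $H_{i,j}$ for $i\in[p]$ and $j\in[T]$. Let $f_1$ be the zero flow, so that $d_{G,f_1}=0$.
\item For $i=1,\ldots,p-1$:
 \begin{enumerate}
 \item Define the flow $f_{i+1}$ implicitly, on each edge $e=uv$, by
 \[ f_{i+1}(u,v)=\sign\sum_{j=1}^Tg_{H_{i,j}+e,\,f_i}(u,v). \]
 \item Evaluate and store $f_{i+1}$ on the edges of all samples.
 \item In pass $i+1$, evaluate $f_{i+1}$ on each arriving edge and accumulate $d_{G,f_{i+1}}$.
 \end{enumerate}
\item Output the cut and the value $\hat\lambda$ that \Cref{lem:solve} returns for $H_{p,1}$ and $f_p$.
\end{enumerate}

To evaluate $f_{i+1}$ on an edge $e$, we compute $f_2,\ldots,f_{i+1}$ on $e$ in order. Each takes $T$ calls to \Cref{lem:solve}, which need only stored data and the preceding value on $e$. All capacities in these calls are polynomially bounded integers. The time is therefore polynomial, and the space is $\tilde O(nD)=\tilde O(n/\epsilon^{\gamma_p})$.

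For correctness, fix probabilities $q_e$ with the properties in \Cref{thm:sampling}. An exact max-flow $f$ satisfies $R_{G,f}(S)=\ex(S)$ for every $(s,t)$-cut. We track a relaxation of this identity.

\begin{definition}
A flow $f$ is \emph{$\eta$-tight} if $R_{G,f}(S)\le8(\ex(S)+\eta\lambda)$ for every $(s,t)$-cut $S$.
\end{definition}

Let $\eta_1=1$ and $\eta_{i+1}=\sqrt{128\eta_i/D}$. Then $\eta_{i+1}=(128/D)^{1-2^{-i}}$, so the sequence decreases and $\eta_{p+1}=\epsilon/2$. The zero flow is $\eta_1$-tight. The next two lemmas show that a tight flow gives an accurate estimate, which in turn gives a tighter flow.

\begin{lemma}\label{lem:estimate}
Let $f$ be a fixed $\eta_i$-tight flow and $H$ a sample. With high probability, the cut $\hat S$, value $\hat\lambda$ and flow $g$ from \Cref{lem:solve} satisfy $\ex(\hat S)\le2\eta_{i+1}\lambda$, $|\hat\lambda-\lambda|\le\eta_{i+1}\lambda/2$, and
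\[ R_{H,g}(S)\le\tfrac32\ex(S)+\eta_{i+1}\lambda\qquad\text{for every $(s,t)$-cut $S$.} \]
\end{lemma}
\begin{proof}
Apply \Cref{thm:sampling} with $\theta=\eta_{i+1}/(32\eta_i)\le1/32$, for which $1/(\theta D)=\eta_{i+1}/4$. By~\eqref{eq:split}, every $(s,t)$-cut satisfies
\[ |\Phi_{H,f}(S)-c_G(\partial S)|\le8\theta(\ex(S)+\eta_i\lambda)+\frac{\eta_{i+1}}4(\ex(S)+\lambda)\le\frac{\ex(S)+\eta_{i+1}\lambda}2. \]
Equivalently,
\[ \tfrac12\ex(S)-\tfrac12\eta_{i+1}\lambda\ \le\ \Phi_{H,f}(S)-\lambda\ \le\ \tfrac32\ex(S)+\tfrac12\eta_{i+1}\lambda. \]
The left inequality at $\hat S$ and the right inequality at a true min-cut give the bounds on $\hat\lambda$ and $\ex(\hat S)$. The last claim follows from the right inequality and $R_{H,g}(S)\le\Phi_{H,f}(S)-\hat\lambda$.
\end{proof}

\begin{lemma}\label{lem:vote}
If $f_i$ is $\eta_i$-tight, then $f_{i+1}$ is $\eta_{i+1}$-tight with high probability.
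\end{lemma}
\begin{proof}
Condition on the samples $H_{i',j}$ with $i'<i$. They determine $f=f_i$ and are independent of $H_{i,1},\ldots,H_{i,T}$. Define a flow $\bar g$ on all of $G$ by
\[ \bar g(u,v)=\E_H\big[g_{H+e,f}(u,v)\big]\qquad\text{for }e=uv. \]
Since edges are sampled independently, $H+e$ is distributed as $H$ conditioned on $e\in H$. Hence, for every $(s,t)$-cut $S$,
\[ \E_H\big[R_{H,g_{H,f}}(S)\big]=\sum_{(u,v)\in\vec\partial S}q_{uv}\cdot\frac{c_G(uv)}{q_{uv}}\big(1-\bar g(u,v)\big)=R_{G,\bar g}(S). \]
We bound the left side by \Cref{lem:estimate}. Residual capacities in $H$ are always polynomially bounded and $\eta_{i+1}\lambda\ge1/(2n)$, so the failure event of that lemma contributes at most $\eta_{i+1}\lambda$ to the expectation. Thus
\begin{equation}\label{eq:mean}
R_{G,\bar g}(S)\le2(\ex(S)+\eta_{i+1}\lambda)\qquad\text{for every $(s,t)$-cut $S$.}
\end{equation}

It remains to compare $f_{i+1}$ with $\bar g$, which we can do edge by edge. The sum defining $f_{i+1}(u,v)$ has $T$ independent terms in $[-1,1]$, each with mean $\bar g(u,v)$. By Hoeffding's inequality and a union bound over the edges, with high probability each of these averages is within $1/2$ of its mean. In that case $f_{i+1}(u,v)\ne1$ implies $\bar g(u,v)\le1/2$. So $1-f_{i+1}(u,v)\le4(1-\bar g(u,v))$ in both directions of every edge. Summing over $\vec\partial S$ and applying~\eqref{eq:mean} proves the lemma.
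\end{proof}

By induction, $f_p$ is $\eta_p$-tight with high probability, and it is independent of $H_{p,1}$. Since $\eta_{p+1}=\epsilon/2$, \Cref{lem:estimate} shows that both outputs have the required accuracy. This proves \Cref{thm:upper}.

\section{Sampling Residual Graphs}\label{sec:sampling}

We now prove the sampling primitive. It is a variant of the sparsification theorems for balanced directed cuts in~\cite{CCPS21,GHRS25}, in the additive form that we need.

\Sampling*

Let $L$ be the Laplacian of $G$, and let $b_{uv}=\1_u-\1_v$. The \emph{effective resistance} of $e=uv$ is $r_e=b_{uv}^\top L^+b_{uv}$. We use three standard facts: adding edges never increases $r_e$; the sum $\sum_ec_G(e)r_e$ is at most $n$; and $1/c_G(\partial S)\le r_e\le1$ whenever $e\in\partial S$. Set $\rho=\Theta(D\log^2n)$ with a sufficiently large constant.

\begin{lemma}\label{lem:draw}
In one pass, polynomial time and $\tilde O(nD)$ space, we can with high probability choose probabilities $q_e\ge\min\{1,\rho c_G(e)r_e\}$ satisfying the first property in \Cref{thm:sampling}, and draw polylogarithmically many independent samples.
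\end{lemma}
\begin{proof}
A graph whose Laplacian lies between $0.9L$ and $1.1L$ can be computed with high probability in one pass, polynomial time and $\tilde O(n)$ space~\cite{KPPS17}. By a union bound, we have such a sparsifier for every prefix of the stream. A deterministic iterative Laplacian solver on the sparsifier then gives, for any edge seen so far, an estimate $\tilde r_e$ between its current effective resistance and twice that value. Let $q_e$ be $\min\{1,\rho c_G(e)\tilde r_e\}$ for the final estimate, rounded up to a power of two. This satisfies the first property, and $\min\{1,\rho c_G(e)r_e\}\le q_e\le4\rho c_G(e)r_e$.

For each sample, give each arriving edge a fresh uniform $O(\log n)$-bit number $x_e\in(0,1]$, independent of the sparsifier. Keep the edge for as long as $x_e\le4\rho c_G(e)\tilde r_e$ under the current estimate. Every estimate is at least the final resistance, so we never discard an edge with $x_e\le q_e$. These edges form the sample. At any time, the expected number of edges meeting the current threshold is at most $8\rho n$. By a Chernoff bound, we store $O(\rho n)$ edges per sample at all times with high probability.
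\end{proof}

The second property needs a union bound over cuts. For $k=1,2,4,\ldots$, let $E_k$ consist of the edges with $q_e<1$ and $1/(2k)<r_e\le1/k$. Only $O(\log n)$ of these classes are nonempty. The \emph{$k$-pattern} of $S$ is the set of pairs in $\vec\partial S$ whose edge lies in $E_k$. We count patterns in the spirit of Fung~et~al.~\cite{FHHP19}, using the perceptron argument~\cite{Nov62}.

\begin{lemma}\label{lem:count}
For every integer $\alpha\ge1$, the sets $S$ with $c_G(\partial S)\le\alpha k$ have at most $n^{8\alpha}$ distinct $k$-patterns.
\end{lemma}
\begin{proof}
Start with the vector $x=0$. While some ordered pair $(u,v)$ with $uv\in E_k$ has $b_{uv}^\top(\1_S-x)\ge1/2$, add $\frac k2L^+b_{uv}$ to $x$. The nonnegative quantity $(\1_S-x)^\top L(\1_S-x)$ starts at $c_G(\partial S)$, and each step changes it by
\[ -k\,b_{uv}^\top(\1_S-x)+\frac{k^2}4r_{uv}\le-\frac k4. \]
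So there are at most $4\alpha$ steps. At the end, $b_{uv}^\top\1_S$ is the unique integer nearest to $b_{uv}^\top x$ for every $uv\in E_k$. The sequence of chosen pairs determines $x$, and hence the pattern. There are at most $(n^2)^{4\alpha}$ such sequences.
\end{proof}

\begin{proof}[Proof of \Cref{thm:sampling}]
Use the probabilities from \Cref{lem:draw}. The contribution of a fixed $k$-pattern to $R_{H,f}$ is a sum of independent variables in $[0,4k/\rho]$. Its mean $\mu$ is the contribution of the same pattern to $R_{G,f}$. By Bernstein's inequality, with probability at least $1-2e^{-h}$ it deviates from $\mu$ by at most
\[ \sqrt{\frac{8\mu kh}\rho}+\frac{4kh}\rho\le\theta\mu+\frac{8kh}{\theta\rho}. \]
For the patterns counted by \Cref{lem:count}, take $h=K\alpha\ln n$ with $K$ a large constant. A union bound shows that with high probability these inequalities hold for all $k$, all $\alpha$, and all such patterns.

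If $S$ has a nonempty $k$-pattern, then $c_G(\partial S)\ge k$, so $\alpha=\lceil c_G(\partial S)/k\rceil$ satisfies $\alpha k\le2c_G(\partial S)$. The error from $E_k$ is therefore at most $\theta\mu+16Kc_G(\partial S)\ln n/(\theta\rho)$. Edges with $q_e=1$ cause no error. Summing over the $O(\log n)$ classes gives the theorem.
\end{proof}

\section{Space Lower Bound}

This section derives \Cref{thm:lower} from two primitives: an encoding that $p$ passes cannot read, and a graph whose min-cut removes one layer of the encoding. From now on, $n$ is sufficiently large, $k=\lceil3\log n\rceil$, and $D\ge2$ is a power of two.

The encoding uses the cipher of Dziembowski and Maurer~\cite{DM04}. For messages of length $N$, there are $k$ \emph{tables} $X=(X_1,\ldots,X_k)$, each in $\{0,1\}^{ND+N}$. A \emph{key} is a list of offsets $o\in\{0,\ldots,ND-1\}^k$. It selects the $N$-bit string
\[ \pad(X,o)_u=X_1[o_1+u]\oplus\cdots\oplus X_k[o_k+u],\qquad u\in[N]. \]

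\begin{definition}\label{def:enc}
Fix lengths $N_0,\ldots,N_p\le n$. For each $i\in[p]$, fix a map $\ctrl_i$ that sends a key and a string of length $N_i$ to a string of length $N_{i-1}$. For $y\in\{0,1\}^{N_i}$, the \emph{encoding} $\Enc_i(y)$ is the following random sequence of $ik+1$ \emph{blocks}. If $i=0$, it is the single block $y$. Otherwise, draw uniform tables $X$ and a uniform key $o$ for length $N_i$, let $z=y\oplus\pad(X,o)$, and output
\[ X_1,\ \ldots,\ X_k,\ \Enc_{i-1}(\ctrl_i(o,z)), \]
with fresh randomness in the recursion.
\end{definition}

A \emph{block algorithm} reads the blocks in order in each pass and keeps a $B$-bit state between blocks. Each new state is an arbitrary deterministic function of the old state, the block, and the indices of the pass and the block. The sequence of all states is its \emph{transcript}. We prove the following in \Cref{sec:hiding}.

\begin{restatable}{theorem}{Hiding}\label{thm:hiding}
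Suppose that $B\ge1$ and $16p(pk+1)B\le D\min_iN_i$. For any $y,y'\in\{0,1\}^{N_p}$, the transcripts of a $p$-pass block algorithm on $\Enc_p(y)$ and $\Enc_p(y')$ are within total variation distance $2^{p+2}/n^2$.
\end{restatable}

For the second primitive, we view a cut in a directed graph as a $0/1$ labeling of the vertices, with $1$ for the source side. We use the name of a vertex for its label, so an arc $(u,v)$ of capacity $c$ has \emph{cost} $c\,u(1-v)$. Given an \emph{intended} label $v^*$ for each vertex, put $\delta_v=|v-v^*|$. The \emph{excess} of a set of arcs under a labeling is their cost minus their cost under the intended labeling. The following graph is constructed in \Cref{sec:decoder}.

\begin{restatable}{theorem}{Decoder}\label{thm:decoder}
Let $C_0$ be a sufficiently large constant. Let $1\le\beta\le D\le N\le n$ and $\Lambda\ge(2^{\sqrt{\log D}}\log n)^{C_0}$, where $\beta,D,N,\Lambda$ are powers of two, and put $M=\lceil\sqrt{8\beta\ln n}\rceil$. There are directed graphs $\Gamma(X)$ on a common vertex set, and a map $\ctrl$ independent of $X$, with the following properties.
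\begin{enumerate}
\item There are $\Lambda N$ \emph{input} vertices and at most $\Lambda N$ other vertices, of which $N$ are \emph{outputs}. The capacities are multiples of $1/\beta$ and sum to at most $32\Lambda NDM/\beta$.
\item At each vertex, the capacities of all incident arcs are determined by a single table. At an output, they are independent of $X$.
\item With probability at least $1-1/n$ over uniform $X$, the following holds for every key $o$ and $z\in\{0,1\}^N$. There is an intended labeling, equal to $\ctrl(o,z)$ on the inputs and to $z\oplus\pad(X,o)$ on the outputs, such that under every labeling the excess of $\Gamma(X)$ is at least
\[ \sum_{v\text{ output}}\delta_v-8M\sum_{v\text{ input}}\delta_v. \]
\end{enumerate}
\end{restatable}

Let $\Lambda$ be the least power of two that is at least $(2^{\sqrt{2\log(1/\epsilon)}}\log n)^{C_0}$. Let $N$, and then $D$, be the largest powers of two satisfying
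\begin{equation}\label{eq:params}
N\le\frac n{5\Lambda^p},\qquad D\le\min\big\{N,\ (40\epsilon\Lambda^{2p})^{-\gamma_p}\big\}.
\end{equation}
Assume for now that $D\ge2$. Then $2^p\le\Lambda^p\le n$. Also $D\le\epsilon^{-2}$, so $\Lambda$ is large enough for \Cref{thm:decoder}. Given a message $y\in\{0,1\}^N$, we build an undirected graph $G$ as follows.

\begin{enumerate}
\item Let $N_i=\Lambda^{p-i}N$. For $i\in[p]$, let $\beta_i$ be $D^{2^{1-i}}$ rounded up to a power of two, and let $\Gamma_i,\ctrl_i,M_i$ be given by \Cref{thm:decoder} for $\beta_i,D,N_i$.
\item Draw $\Enc_p(y)$ using the maps $\ctrl_i$. Let $y_i$ be the argument of $\Enc_i$ in the recursion, so that $y_p=y$ and $y_0$ is the last block. Instantiate $\Gamma_i$ with the tables drawn by $\Enc_i$.
\item Set $\tau_p=1$ and $\tau_{i-1}=8M_i\tau_i$. Multiply the capacities in $\Gamma_i$ by $\tau_i$. For $i\ge2$, identify the inputs of $\Gamma_i$ with the outputs of $\Gamma_{i-1}$.
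\item Add $s$ and $t$, with fixed labels $1$ and $0$. For each input $u$ of $\Gamma_1$, add a vertex $u'$ and three arcs of total cost $\tau_0(|u-u'|+|u'-y_0[u]|)$. The second term is the arc $(s,u')$ or $(u',t)$.
\item Make the graph undirected with the standard identity $u(1-v)=\frac12|u-v|+\frac12(u-v)$. Each arc becomes an edge of half its capacity. The linear terms at a vertex $v\ne s,t$ add up to some $h_vv$. Represent this by an edge $vt$ of capacity $h_v$ if $h_v>0$, and by an edge $sv$ of capacity $-h_v$ otherwise. Merge parallel edges and omit edges of capacity zero.
\end{enumerate}

The last step changes the values of all $(s,t)$-cuts by the same constant. There are at most $4N_0+2\le n$ vertices, and we add isolated ones to reach $n$. By the second property in \Cref{thm:decoder}, the capacity between any two vertices is determined by one fixed block of the encoding. We stream the edges grouped by these blocks. Thus any streaming algorithm on $G$, once its randomness is fixed, is a block algorithm on $\Enc_p(y)$.

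\begin{lemma}\label{lem:gap}
With probability at least $1-p/n$, every $(s,t)$-cut of $G$ that disagrees with $y$ on $j$ outputs of $\Gamma_p$ has value at least $\lambda+j$.
\end{lemma}
\begin{proof}
Suppose that the third property in \Cref{thm:decoder} holds for every $\Gamma_i$. The intended labeling of $\Gamma_i$ is $y_{i-1}$ on the inputs and $y_i$ on the outputs, so these labelings are consistent. Give $u'$ the intended label $y_0[u]$. Let $\Delta_i$ be the sum of $\delta_v$ over the vertices that carry $y_i$. The arcs from step~4 have excess at least $\tau_0\Delta_0$, and the scaled $\Gamma_i$ has excess at least $\tau_i\Delta_i-\tau_{i-1}\Delta_{i-1}$. The sum telescopes to $\Delta_p=j$. In particular, the intended labeling is a min-cut, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:mass}
The total capacity of $G$ satisfies $\epsilon(c_G(E)+N)<N/2$.
\end{lemma}
\begin{proof}
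We have $8M_j\le64\sqrt{\ln n}\,D^{2^{-j}}\le\Lambda D^{2^{-j}}$, and therefore
\[ \tau_{i-1}=\prod_{j=i}^p8M_j\le\Lambda^pD^{2^{1-i}-2^{-p}}\le\Lambda^p\beta_iD^{-2^{-p}}. \]
The total capacity of the scaled $\Gamma_i$ is at most
\[ \tau_i\cdot32\Lambda N_iDM_i/\beta_i=4N_{i-1}\tau_{i-1}D/\beta_i\le4N_{i-1}\Lambda^pD^{1/\gamma_p}. \]
Since $\beta_1=D$, step~4 adds $3N_0\tau_0\le3N_0\Lambda^pD^{1/\gamma_p}$. Using $\sum_iN_{i-1}\le2N_0$, the directed graph has total capacity at most $11\Lambda^{2p}ND^{1/\gamma_p}$. Step~5 multiplies this by at most $3/2$. Hence $c_G(E)+N\le18\Lambda^{2p}ND^{1/\gamma_p}$, which is less than $N/(2\epsilon)$ by~\eqref{eq:params}.
\end{proof}

Multiplying all capacities by $2D$ makes them integers of size at most $DN/\epsilon\le n^3$. This does not affect relative error, so we keep the unscaled notation.

\begin{proof}[Proof of \Cref{thm:lower}]
Suppose first that $D\ge2$. Draw a uniform bit $\sigma$ and build $G$ from $y=(\sigma,\ldots,\sigma)$. Assume the event in \Cref{lem:gap}. We show that either kind of output reveals $\sigma$.

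A $(1+\epsilon)$-approximate min-cut has value less than $\lambda+N/2$ by \Cref{lem:mass}. It therefore gives label $\sigma$ to a majority of the outputs of $\Gamma_p$.

For an algorithm that estimates the value, we run it in parallel on two graphs. The graph $G_1$ adds one unit of capacity between $s$ and each output of $\Gamma_p$, and $G_0$ does the same with $t$. By \Cref{lem:gap}, the min-cut value is $\lambda$ in $G_\sigma$ and at least $\lambda+N$ in $G_{1-\sigma}$. By \Cref{lem:mass}, each estimate errs by less than $N/2$. So the smaller estimate identifies $\sigma$.

In either case, a constant number of parallel repetitions recovers $\sigma$ with probability at least $0.9$. Fixing the randomness gives a $p$-pass block algorithm whose transcripts for $\sigma=0$ and $\sigma=1$ are at distance at least $0.8>2^{p+2}/n^2$. By \Cref{thm:hiding}, the original algorithm uses $\Omega(ND/(p^2k))$ bits. By~\eqref{eq:params}, this is at least $\min\{n^2,n/\epsilon^{\gamma_p}\}/\Lambda^{O(p)}$, as required.

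If no $D\ge2$ satisfies~\eqref{eq:params}, then $\min\{n,\epsilon^{-\gamma_p}\}\le\Lambda^{O(p)}$, so for large $C$ a lower bound of $\Omega(n/p)$ suffices. Join $s$ to a set $A$ of nonterminals and $t$ to a set $A'$, by unit edges. Then $\lambda=|A\cap A'|$, so estimating $\lambda$ solves set disjointness, which needs $\Omega(n)$ bits of randomized communication~\cite{Raz92}. For the cut version, let $A'$ be the complement of $A$. The only valid output then reveals $A$, which takes $\Omega(n)$ bits of memory.
\end{proof}

\section{Hiding a String from Several Passes}\label{sec:hiding}

Here we show that each layer of \Cref{def:enc} defeats one more pass.

\Hiding*

We first show that the pad looks uniform given a short transcript. Dziembowski and Maurer~\cite{DM04} prove this kind of statement against an adversary who sees all the tables together. A block algorithm sees them one at a time, which keeps them conditionally independent and permits a short proof, as in the streaming XOR lemma~\cite{AN21}. All distances below are in total variation.

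\begin{lemma}\label{lem:pad}
Let $X$ be uniform tables for length $N$. Let $\Pi$ be a random variable with at most $2^\ell$ values, where $16\ell\le ND$, such that $X_1,\ldots,X_k$ are independent given $\Pi$. Let $o$ be a uniform key independent of $(X,\Pi)$. Then $(\Pi,o,\pad(X,o))$ is within distance $2^{-\ell}+N2^{-k}$ of $(\Pi,o,U)$, where $U\in\{0,1\}^N$ is uniform and independent.
\end{lemma}
\begin{proof}
The values of $\Pi$ with probability below $2^{-2\ell}$ have total probability at most $2^{-\ell}$. Condition on any other value. This increases probabilities by a factor of at most $2^{2\ell}$, so each table has entropy at least its length minus $2\ell$. Define the bias
\[ \phi_{j,a}=\Big|\E\big[(-1)^{X_j[a]}\ \big|\ X_j[1],\ldots,X_j[a-1]\big]\Big|. \]
A bit of bias $\phi$ has entropy at most $1-\phi^2/2$. The chain rule gives $\sum_a\E[\phi_{j,a}^2]\le4\ell\le ND/4$. For fixed $u\in[N]$, the position $o_j+u$ is uniform over $ND$ positions, so $\E[\phi_{j,o_j+u}]\le1/2$ by Cauchy--Schwarz.

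Given $o$ and the bits before position $o_j+u$ in each table $X_j$, the bias of $\pad(X,o)_u$ is $\prod_j\phi_{j,o_j+u}$. The pairs $(X_j,o_j)$ are independent, so this product has expectation at most $2^{-k}$. The conditioning determines the first $u-1$ bits of the pad. By convexity, the expected bias of bit $u$ given only $o$ and these $u-1$ bits is also at most $2^{-k}$. Replacing the bits of the pad by uniform bits, from last to first, therefore costs at most $N2^{-k}$ in total.
\end{proof}

\begin{proof}[Proof of \Cref{thm:hiding}]
Let $\ell=p(pk+1)B\ge k$, which bounds the length of every transcript. Each state depends only on the preceding state and one block. Hence the block sequences consistent with a given prefix of a transcript form a product set.

We show by induction that for all $y,y'$, the transcripts of an $i$-pass block algorithm on $\Enc_i(y)$ and $\Enc_i(y')$ are within distance $\zeta_i=4(2^i-1)/n^2$. For $i=0$, the transcripts are empty. For $i\ge1$, write $\Enc_i(y)=(X,Y)$, where $Y=\Enc_{i-1}(\ctrl_i(o,z))$ and $z=y\oplus\pad(X,o)$. Let $\Pi$ be the transcript up to the moment that pass $i$ finishes reading $X$. Let $\Pi'$ be the same prefix on input $(X,Y')$, where $Y'=\Enc_{i-1}(0\cdots0)$ is independent of $X$ and $o$.

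Fix $X$ and $o$. With $X$ hardwired, the first $i-1$ passes form an $(i-1)$-pass block algorithm on the remaining blocks. Its transcript determines $\Pi$, or $\Pi'$, in the same way. By induction, $(X,o,\Pi)$ and $(X,o,\Pi')$ are within distance $\zeta_{i-1}$. So are $(\Pi,o,z)$ and $(\Pi',o,z)$.

Since $X_1,\ldots,X_k,Y'$ are independent, the product property shows that the tables are independent given $\Pi'$. By \Cref{lem:pad}, $(\Pi',o,z)$ is within distance $2^{-\ell}+N_i2^{-k}\le2/n^2$ of $(\Pi',o,U)$. This last distribution does not depend on $y$. Hence the distributions of $(\Pi,o,z)$ for $y$ and for $y'$ are within distance $2\zeta_{i-1}+4/n^2=\zeta_i$.

It remains to check that the rest of pass $i$ reveals nothing more. Given $(o,z)$, the variables $X$ and $Y$ are independent. The event $\Pi=\pi$ has the form $\{X\in\mathcal X_\pi,\ Y\in\mathcal Y_\pi\}$, for sets that do not depend on $y$. So given $(\pi,o,z)$, the distribution of $Y$ is that of $\Enc_{i-1}(\ctrl_i(o,z))$ conditioned on $\mathcal Y_\pi$, whatever $y$ is. The full transcript is a function of $\Pi$ and $Y$. It is thus obtained from $(\Pi,o,z)$ by the same randomized map for $y$ and $y'$, which cannot increase the distance.
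\end{proof}

\section{Decryption by a Minimum Cut}\label{sec:decoder}

Our last task is to build the graph that removes one layer of encryption.

\Decoder*

We assemble $\Gamma(X)$ from \emph{gadgets}, which are sets of arcs. A gadget gives \emph{support} $\omega$ to a vertex $v$ and puts \emph{loads} $\ell_u$ on other vertices $u$ if its excess is always at least $\omega\delta_v-\sum_u\ell_u\delta_u$. Supports and loads add up over gadgets. For the third property, it is therefore enough that every input has load at most $8M$, every output has support $1$ and no load, and every other vertex has at least as much support as load.

The first gadget copies a label when told to do so. A \emph{switch} of weight $\omega$ from $u$ to $v$ has a private vertex $A$ and two \emph{controls} $P,Q$ with $Q^*=1-P^*$. Its cost is
\[ \omega\big(|u-A|+|A-v|+2A(1-P)+Q(1-u)+Q(1-v)\big), \]
where each absolute value is a pair of opposite arcs. Its total capacity is $8\omega$. The switch is \emph{on} if $P^*=1$, in which case we require $u^*=v^*$ and set $A^*=u^*$. Otherwise it is \emph{off}, and $A^*=0$.

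\begin{lemma}\label{lem:switch}
A switch that is on gives support $\omega$ to $v$, and its only load is $\omega$ on $u$. The only loads of a switch that is off are $2\omega$ on each control.
\end{lemma}
\begin{proof}
If the switch is on, its intended cost is $0$, and its cost is always at least $\omega|u-v|\ge\omega(\delta_v-\delta_u)$. Suppose it is off. With $P=0$ and $Q=1$, the cost is exactly $2\omega$ if $A=0$ and at least $2\omega$ if $A=1$, for all labels of $u$ and $v$. Flipping either control changes the cost by at most $2\omega$.
\end{proof}

Unless we specify otherwise, the controls of each switch are two new inputs, so $\ctrl$ can turn each switch on or off as a function of the key.

To read a table, we need a dense graph in which we can select an induced matching by marking vertices. We use a variant of the geometric constructions of Ruzsa and Szemer\'edi~\cite{RS78} and Alon, Moitra and Sudakov~\cite{AMS12}. Let $m=D/\beta$, $\kappa=\lceil\sqrt{\log D}\rceil$ and $\nu=\lceil m^{1/\kappa}\rceil\le2^\kappa$. Fix any set $W\subseteq\{0,\ldots,\nu-1\}^\kappa$ of size $m$, and let $J=\{0,\ldots,4\kappa\nu^2\}$. The \emph{left nodes} are the pairs $(x,l)\in W\times J$, and the \emph{right nodes} are the pairs $(x',l')\in(W+W)\times J$. They are adjacent if
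\[ x'-x\in W\qquad\text{and}\qquad l'-l=\|x'-x\|_2^2. \]
Left nodes have degree at most $m$. Since $|W+W|\le(2\nu)^\kappa\le4^\kappa m$, there are $2^{O(\kappa)}m$ nodes. Given an \emph{address} $\alpha\in W$, call a left node \emph{active} if $l=2\langle x,\alpha\rangle+\|\alpha\|_2^2$, and a right node \emph{active} if $l'=2\langle x',\alpha\rangle$.

\begin{lemma}\label{lem:induced}
For each $x\in W$, exactly one left node $(x,l)$ is active. It has exactly one active neighbor, and this neighbor has $x'=x+\alpha$. Each active right node has at most one active neighbor.
\end{lemma}
\begin{proof}
The values of $l$ and $l'$ prescribed for active nodes lie in $J$, so each $x$ and each $x'$ has one active node. For a pair of active nodes,
\[ l'-l=2\langle x'-x,\alpha\rangle-\|\alpha\|_2^2=\|x'-x\|_2^2-\|x'-x-\alpha\|_2^2. \]
Hence they are adjacent exactly when $x'-x=\alpha$.
\end{proof}

We now store $\beta^2$ bits on each edge of this graph, by placing their Hadamard transforms in the capacities. Hadamard encodings were used for cut sketching lower bounds in~\cite{CLL24}. Here they let a load of about $\sqrt\beta$ buy a factor $\sqrt\beta$ saving in total capacity.

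\begin{lemma}\label{lem:lookup}
For every $D\times D$ bit matrix there is a \emph{lookup} graph on a fixed set of $2^{O(\kappa)}D$ vertices, with one \emph{result} vertex per column, such that the following holds. If the entries within each column are independent and uniform, then with probability at least $1-2D^2/n^4$, for every row there is an intended labeling in which the results spell that row and the labels of the inputs depend only on the row index. Each result has support $4$ and no load, each input has load at most $8M$, and every other vertex has at least as much support as load.
\end{lemma}
\begin{proof}
Index the rows by $(\alpha,h)\in W\times[\beta]$ and the columns by $(x,a)\in W\times[\beta]$. Write the entries as $Z_{\alpha,h,x,a}\in\{-1,1\}$, with $+1$ for the bit $1$. Let $\chi$ be a $\beta\times\beta$ Hadamard matrix, and define
\[ w_{\alpha,x,a,b}=\sum_{h}\chi_{hb}Z_{\alpha,h,x,a},\qquad\text{so that}\qquad\sum_b\chi_{hb}\,w_{\alpha,x,a,b}=\beta Z_{\alpha,h,x,a}. \]
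We truncate each $w$ to $[-M,M]$. Each of these $D^2$ numbers is a sum of $\beta$ independent uniform signs, so by Hoeffding's inequality it is changed with probability at most $2e^{-M^2/(2\beta)}\le2/n^4$. In the analysis, we assume that none is changed.

For each right node $(x',l')$ and $b\in[\beta]$, create two inputs $V^+_{x',l',b}$ and $V^-_{x',l',b}$. For each left node $(x,l)$ and $a\in[\beta]$, create a vertex $U=U_{x,l,a}$, an input $I=I_{x,l,a}$, and a gadget of cost
\begin{equation}\label{eq:read}
4M\,U(1-I)+\frac4\beta\sum_{(x',l')\sim(x,l)}\ \sum_{b\in[\beta]}\ \sum_{\pm}\big(M\pm w_{x'-x,x,a,b}\big)\,V^\pm_{x',l',b}\,(1-U).
\end{equation}
All coefficients are nonnegative, so this is a set of arcs. Also add a switch of weight $4$ from $U$ to the result for column $(x,a)$.

To read row $(\alpha,h)$, use the address $\alpha$. The intended label of $V^\pm_{x',l',b}$ is $1$ exactly when $(x',l')$ is active and $\chi_{hb}=\pm1$. There are two cases for a left node $(x,l)$.

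If it is inactive, set $I^*=U^*=1$ and turn the switch off. The intended cost of~\eqref{eq:read} is $0$, so its excess is nonnegative and it causes no load.

If it is active, set $I^*=0$, let $U^*$ be the bit represented by $Z=Z_{\alpha,h,x,a}$, and turn the switch on. Drop from~\eqref{eq:read} all terms whose input $V$ has intended label $0$. By \Cref{lem:induced}, exactly $\beta$ terms of the sum remain, and they have $x'-x=\alpha$. Their coefficients are at most $8M/\beta$ each, and add up to
\[ \frac4\beta\sum_b\big(M+\chi_{hb}\,w_{\alpha,x,a,b}\big)=4(M+Z). \]
We have $U(1-I)\ge U-\delta_I$, and $V(1-U)\ge(1-U)-\delta_V$ for the remaining $V$. So the cost of~\eqref{eq:read} is at least
\[ 4M+4Z(1-U)-4M\delta_I-\frac{8M}\beta\sum_{\text{remaining }V}\delta_V, \]
with equality for the intended labeling. For either sign of $Z$, the term $4Z(1-U)$ exceeds its intended value by $4\delta_U$. The gadget thus gives support $4$ to $U$, with loads $4M$ on $I$ and $8M/\beta$ on each remaining $V$.

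By \Cref{lem:induced}, each $V$ is loaded by the gadgets of at most one left node. There are $\beta$ of these, for a total load of at most $8M$. By \Cref{lem:switch}, the switches put load $4$ on each active $U$, no load on the inactive ones or on the results, and load at most $8$ on their controls. Each result receives support $4$ from the one switch into it that is on.
\end{proof}

With \Cref{lem:switch,lem:lookup} in hand, we compute the pad in three stages: look up a row, shift it, and add over the tables.

\begin{proof}[Proof of \Cref{thm:decoder}]
Arrange $X_j$ as a $D\times2N$ matrix with entry $X_j[rN+c]$ in row $r\in\{0,\ldots,D-1\}$ and column $c\in[2N]$. The entries in one column are distinct bits of $X_j$. Split the columns into groups of $D$, and build a lookup for each group, set to read row $\lfloor o_j/N\rfloor$. Call their $2N$ results layer $0$.

For $i=1,\ldots,\log N$, layer $i$ has a vertex at each position $c\in[2N-2^i+1]$. This vertex receives two switches of weight $4$, from positions $c$ and $c+2^{i-1}$ of layer $i-1$. If the binary digit of $o_j$ with place value $2^{i-1}$ is $0$, only the first is on, and otherwise only the second. Every vertex in a layer has support $4$ and load at most $4$. For $u\in[N]$, position $u$ of the last layer is a vertex $K_{j,u}$ with intended label $X_j[o_j+u]$ and, so far, no load. Repeating the construction with the complement of $X_j$ gives a vertex $\bar K_{j,u}$ with the opposite intended label.

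For each $u\in[N]$, create vertices $F_{j,u}$ and $\bar F_{j,u}$ for $j=0,\ldots,k$. The intended label of $F_{j,u}$ is
\[ z_u\oplus X_1[o_1+u]\oplus\cdots\oplus X_j[o_j+u], \]
and that of $\bar F_{j,u}$ is the opposite. The vertices with $j=0$ are inputs, and the vertices $F_{k,u}$ are the outputs. For each $j\ge1$, add four switches of weight $1$:
\begin{itemize}
\item from $F_{j-1,u}$ to $F_{j,u}$ and from $\bar F_{j-1,u}$ to $\bar F_{j,u}$, with controls $(P,Q)=(\bar K_{j,u},K_{j,u})$;
\item from $F_{j-1,u}$ to $\bar F_{j,u}$ and from $\bar F_{j-1,u}$ to $F_{j,u}$, with controls $(P,Q)=(K_{j,u},\bar K_{j,u})$.
\end{itemize}
Two of them are on, and these join vertices with equal intended labels. They give support $1$ to both vertices with index $j$, and put load $1$ on both vertices with index $j-1$. The two that are off put a total load of $4$ on each of $K_{j,u}$ and $\bar K_{j,u}$, which equals their support.

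The intended labels of all inputs depend only on $(o,z)$, and this defines $\ctrl$. There are $4kN/D$ lookups, so all of them satisfy \Cref{lem:lookup} except with probability $8kND/n^4\le1/n$. Summing the supports and loads proves the third property.

The only capacities that depend on $X$ are those of the arcs $(V,U)$ in~\eqref{eq:read}. Each endpoint of such an arc belongs to one lookup and is not an output. This proves the second property.

Finally, the number of vertices is $kN(2^{O(\kappa)}+O(\log N))\le\Lambda N$ for large $C_0$. We add isolated inputs with intended label $0$ until there are exactly $\Lambda N$ inputs. All capacities are multiples of $1/\beta$. A switch has total capacity at most $32$, and a gadget~\eqref{eq:read} has total capacity at most $4M+8mM\le12DM/\beta$. Each gadget has its own non-input vertex, $A$ or $U$, so the total capacity is at most $32\Lambda NDM/\beta$. This proves the first property.
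\end{proof}

\end{document}
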